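\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.75]{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{unthm}{Theorem}
\newtheorem*{uncon}{Conjecture}
\theoremstyle{definition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The Erd\H{o}s--Szekeres problem in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor, how many points in general position force $n$ points that some projective transformation puts in convex position. The answer is $\Theta(2^n/\sqrt n)$. The same holds for generalized configurations or, dually, for the number of pseudolines that force $n$ of them to bound a common cell. This gives the order of growth in a problem of Harborth and M\"oller, for which the best upper bounds were $2^{n+O(n^{1/3})}$ for lines and $2^{n+O(\sqrt{n\log n})}$ for pseudolines. In particular, for large $n$ the upper bound $2^{n-2}+1$ predicted by the conjectures of Erd\H{o}s and Szekeres and of Goodman and Pollack is valid up to projective equivalence.
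\end{abstract}

\maketitle

\section{Introduction}

\subsection{Points in convex position}
Let $f(n)$ be the least integer such that among any $f(n)$ points in the plane, no three on a line, there are $n$ in convex position. Erd\H{o}s and Szekeres proved in 1935 that $f(n)$ exists \cite{ES1}, and they later showed that $f(n)\ge 2^{n-2}+1$ \cite{ES2}.

\begin{uncon}[Erd\H{o}s--Szekeres]
$f(n)=2^{n-2}+1$.
\end{uncon}

For eighty years the upper bound remained $4^{n-o(n)}$, until Suk \cite{Suk} proved that $f(n)=2^{n+o(n)}$. The error term was reduced by Holmsen, Mojarrad, Pach and Tardos \cite{HMPT}, and again very recently.

\begin{unthm}[Hu--Shao--Shen \cite{HSS}]
$f(n)\le 2^{n+O(n^{1/3})}$.
\end{unthm}

Baek and Balko \cite{BB} showed that $2^{n-2}+1$ is the exact threshold for a relaxation, in which the upper and lower chains of the polygon need to share only one endpoint.

\subsection{Generalized configurations and convex bodies}
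In a \emph{generalized configuration} the lines joining the points are replaced by an arrangement of pseudolines. Let $g(n)$ be the corresponding analogue of $f(n)$. Goodman and Pollack \cite{GP} conjectured that $g(n)=f(n)$. Bisztriczky and Fejes T\'oth \cite{BFT} made the same conjecture for the analogue $h_0(n)$ concerning disjoint convex bodies. The two questions are linked through the analogue $h_1(n)$ for non-crossing bodies.

\begin{unthm}[Dobbins--Holmsen--Hubard \cite{DHH}]
$g(n)=h_1(n)$.
\end{unthm}

The proof passes to the dual plane, where a configuration becomes a system of curves and convex position is read off the upper envelope. We work in the same picture.

\subsection{The projective problem}
Convex position depends on the choice of the line at infinity. Call a point set \emph{cyclic} if some choice of that line puts it in convex position. In affine terms, a cyclic set is a convex polygon or a \emph{double chain}, that is, two convex chains facing each other like the branches of a hyperbola.

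Dually, a set of lines in the projective plane is cyclic if one cell of their arrangement has an edge on each of them. This definition also applies to pseudolines, and hence to generalized configurations. Let $f^*(n)$ be the least integer such that every simple arrangement of $f^*(n)$ lines has a cyclic subset of size $n$, and define $g^*(n)$ in the same way for pseudolines.

Harborth and M\"oller \cite{HM} posed the problem of determining these functions, and found the value $9$ for $n=6$. The corresponding problem for cells of the Euclidean plane behaves differently, and has the answer $4^{n-o(n)}$ \cite{BRT}.

\begin{unthm}[Balko--Scheucher--Valtr \cite{BSV}]
$f^*(n)\ge 2^{n-O(\log n)}$.
\end{unthm}

The available upper bounds are those inherited from the affine problem, so the situation is as follows.
\begin{gather*}
2^{n-O(\log n)}\ \le\ f^*(n)\ \le\ f(n)\ \le\ 2^{n+O(n^{1/3})},\\
f^*(n)\ \le\ g^*(n)\ \le\ g(n)\ \le\ 2^{n+O(\sqrt{n\log n})}.
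\end{gather*}
The last bound is from \cite{HMPT}. All logarithms are to base $2$.

\subsection{Our results}
We find the order of magnitude of both projective functions.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that for all $n\ge3$,
\[
c\,\frac{2^n}{\sqrt n}\ \le\ f^*(n)\ \le\ g^*(n)\ \le\ C\,\frac{2^n}{\sqrt n}.
\]
\end{theorem}

Thus any $2^{n-2}+1$ points in general position, in the Euclidean plane or in a generalized configuration, contain a cyclic set of size $n+\frac12\log n-O(1)$. The theorem also shows that the projective form of the Goodman--Pollack conjecture holds up to a constant factor.

Two sets are \emph{mutually avoiding} if no line or pseudoline spanned by one of them meets the convex hull of the other. Every set of $N$ points contains two such sets of size $\Omega(\sqrt N)$ \cite{Aronov}, and in general no more can be guaranteed \cite{Valtr}. The upper bound in Theorem \ref{main} comes from the fact that nearly extremal configurations do much better.

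\begin{theorem}\label{avoid}
For every $\alpha>0$ there is a $\beta>0$ with the following property. If a generalized configuration of $N\ge2$ points in general position has no cyclic subset with more than $n$ points, and $N\ge\alpha\binom{n}{\lfloor n/2\rfloor}$, then it contains two mutually avoiding sets of size at least $\beta N$.
\end{theorem}

The argument runs as follows. In two mutually avoiding sets, convex chains that face away from each other combine into a convex polygon, much as in Suk's proof \cite{Suk}. Chains that face each other combine into a double chain. When both are bounded, the cups--caps theorem shows that one of the two sets has at most $\binom{n}{\lfloor n/2\rfloor}$ points.

To find large avoiding sets, we cut the dual curves into labeled arcs so that arcs with equal labels never cross. It is easy to do this with $O(n^2)$ labels. The main step shows that, in a nearly extremal configuration, such a labeling can be replaced by one whose complexity is only polylogarithmic in the old complexity. The least possible complexity is therefore bounded. The framework is set up in Section \ref{sec:upper}, and the main step is carried out in Section \ref{sec:improve}. The lower bound uses the same sets as \cite{BSV}, and a short proof is included in Section \ref{sec:lower}.

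\begin{remark}
The cyclic set that we find may be a double chain. Theorem \ref{main} therefore does not improve the bounds on $f(n)$ and $g(n)$, and the affine conjectures remain open.
\end{remark}

\section{Proof of the upper bound}\label{sec:upper}

\subsection{Duality}
A \emph{wire} is a continuous function $p:\R\to\R$ with $p(t+1)=-p(t)$. We refer to $t$ as time. An \emph{arrangement} is a finite set of wires such that any two agree at exactly one time in $(0,1)$ and differ at time $0$, and no three pass through a common point. We say that $q$ \emph{overtakes} $p$ at time $t$ if $q(t)=p(t)$ and $q>p$ on $(t,t+1)$. In that case $q<p$ on $(t-1,t)$, and $p$ overtakes $q$ at time $t+1$.

Identifying $(t,y)$ with $(t+1,-y)$ and adding one point $\infty$ gives a projective plane in which the wires are pseudolines. Every simple pseudoline arrangement arises in this way, by unrolling its wiring diagram \cite{Goodman}. For a planar point set, the wires are the support functions $t\mapsto\langle p,(\cos\pi t,\sin\pi t)\rangle$, as in \cite{DHH}.

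In Sections \ref{sec:upper} and \ref{sec:improve}, \emph{$P$ is an arrangement of $N$ wires with no cyclic subset of more than $n$ wires}, and all sets of wires are subsets of $P$. We write
\[
M_j=\binom{j}{\lfloor j/2\rfloor},\qquad M=M_n=\Theta(2^n/\sqrt n).
\]
For a set $K$ of wires, $\max K$ and $\min K$ denote its upper and lower envelopes. A \emph{vertex} of an envelope is a point where it passes from one wire to another.

\begin{obs}\label{cells}
Let $K_1,K_2$ be disjoint non-empty sets of wires, and count times modulo $2$.
\begin{enumerate}
\item The envelope $\max(K_1\cup K_2)$ has at most $n$ vertices.
\item The envelopes $\max K_1$ and $\min K_2$ together have at most $n$ vertices at times when $\max K_1<\min K_2$.
\end{enumerate}
\end{obs}

Indeed, an intersection of open half-circles of $\R/2\mathbb Z$ is connected. So each wire appears at most once on the upper envelope, and the wires that appear bound the cell containing $\infty$. For the same reason, the times with $\max K_1<\min K_2$ form a single interval. Over this interval the two envelopes enclose a cell, to which each wire contributes at most one edge.

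\subsection{Avoiding sets}
A point $(t,y)$ \emph{meets} a set $B$ of wires if $\min B(t)\le y\le\max B(t)$. Two sets are \emph{separated} if at time $0$ one of them lies entirely below the other. We say that $A$ \emph{avoids} $B$ if they are separated and no crossing of two wires of $A$ meets $B$. This property passes to subsets of $A$ and of $B$. Sets that avoid each other are dual to mutually avoiding point sets.

If a wire $p$ is separated from $B$, then during $(0,1)$ it meets $B$ exactly from its first crossing with $B$ to its last. Shifting time by one unit reverses the order at time $0$ and preserves all the notions above. So we may always choose which of two separated sets starts below the other.

\begin{obs}\label{order}
If $B$ avoids $A$, then during $(0,1)$ all wires of $A$ cross the wires of $B$ in the same order.
\end{obs}

To check this, take $q,q'\in B$. The order in which $p\in A$ crosses them is determined by whether $p$ passes above or below their crossing, and this does not depend on $p$.

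\subsection{Rising paths}
A \emph{rising path} of \emph{length} $m\ge0$ consists of wires $p_0,\dots,p_m$ and times $t_1<\dots<t_m$ such that $p_i$ overtakes $p_{i-1}$ at time $t_i$. These $m$ crossings are its \emph{turns}.

Let $o$ be a wire separated from a set $X$. For $p\in X$ let $s_p\in(0,2)$ be the time at which $p$ overtakes $o$. The times $s_p$ lie all in $(0,1)$ or all in $(1,2)$. For an integer $j$, the interval $(s_p+j,s_p+j+1)$ is the \emph{$o$-phase} $j$ of $p$. A wire is above $o$ in its even phases and below $o$ in its odd phases.

A crossing of two wires of $X$ has the same phase on both, since the two phases have equal parity and differ by at most one. The phases of the turns of a rising path in $X$ are therefore well defined and nondecreasing. The path is \emph{in phase $j$} if all its turns are. Let $\ell_j(X,o)$ be the greatest length of a rising path in $X$ in phase $j$. This depends only on the parity of $j$, and we put
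\[
\ell(X,o)=\ell_0(X,o)+\ell_1(X,o).
\]

\begin{lemma}\label{turns}
If a rising path is in a single phase, then each of its turns lies on the upper envelope of its wires.
\end{lemma}

\begin{proof}
Consider the turn at time $t_j$ and a wire $p_i$. Suppose that some turn on $p_i$ occurs less than one unit of time from $t_j$. Then at time $t_j$ we have $p_i\le p_{i+1}\le\dots\le p_j$ if $i\le j$, and $p_i\le p_{i-1}\le\dots\le p_j$ if $i>j$. In either case $p_i$ is not above the turn.

Let the path be in phase $0$, so that $s_{p_i}-1<t_j<s_{p_i}+2$. If $p_i$ were above the turn, it would be above $o$ at time $t_j$, and hence in its phase $0$. Then $t_j$ would be less than one unit from the turns on $p_i$, a contradiction.

For a path in an odd phase it suffices to show that $t_m-t_1<1$. Otherwise choose $h$ with $t_h<t_1+1\le t_{h+1}$. At time $t_1+1$ we have $o>p_h\ge p_{h-1}\ge\dots\ge p_1$. But $p_1<o$ at time $t_1$, so $p_1>o$ at time $t_1+1$.
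\end{proof}

The next lemma is the only use we make of the hypothesis on $P$.

\begin{lemma}\label{join}
Suppose that $B$ avoids $A$, and let $o\in B$ and $o'\in A$. A rising path in $A$ in $o$-phase $j$ has at most $n-\ell_j(B,o')$ turns that do not meet $B$. In particular, if $A$ and $B$ avoid each other, then
\[
\ell_j(A,o)+\ell_j(B,o')\le n\qquad(j=0,1).
\]
\end{lemma}

\begin{proof}
Let $K_1$ be the set of wires of the given path. Let $K_2$ be the set of wires of a longest rising path in $B$ in $o'$-phase $j$. We count the turns of the first path that do not meet $B$, together with all turns of the second path, none of which meets $A$. The turns of either path have distinct times modulo $2$.

If $j$ is even, each counted turn lies above all wires of the other path. By Lemma \ref{turns} it is a vertex of $\max(K_1\cup K_2)$, and Observation \ref{cells}(1) applies.

If $j$ is odd, each counted turn lies below all wires of the other path. A counted turn of the first path is then a vertex of $\max K_1$ at a time when $\max K_1<\min K_2$. A turn of the second path is a vertex of $\max K_2$ at a time when $\max K_2<\min K_1$. One unit later it gives a vertex of $\min K_2$ at a time when $\max K_1<\min K_2$. Now Observation \ref{cells}(2) applies.
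\end{proof}

\subsection{Ranks}
We use a version of the lattice path proof of the cups--caps theorem; compare \cite{MS,NY,Baek,BB,HSS}. Let $o$ be separated from $X$, and put $a=\ell_0(X,o)$ and $b=\ell_1(X,o)$. For $p\in X$ and $s_p\le t<s_p+1$, consider the rising paths in $X$ whose last wire is $p$. Let $x_p(t)$ be the greatest length of such a path in phase $0$ with all turns at times at most $t$. Let $y_p(t)$ be the greatest length of one in phase $1$ with all turns at times at most $t+1$. The \emph{rank} of $p$ at time $t$, relative to $o$, is
\[
z_p(t)=(x_p(t),y_p(t)).
\]
It is a lattice point of the \emph{rank box} $[0,a]\times[0,b]$, and both coordinates are nondecreasing in $t$. Extend the ranks of $p$ to a monotone lattice path from $(0,0)$ to $(a,b)$, and call it the \emph{staircase} of $p$.

Any two wires of $X$ have exactly one crossing in phase $0$. If $q$ overtakes $p$ there, at time $t$, then we can append this turn, or the one at time $t+1$, to a longest path. This gives
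\begin{equation}\label{incomp}
x_q(t)>x_p(t),\qquad y_q(t)<y_p(t).
\end{equation}
No monotone lattice path contains both ranks. Hence the staircases are distinct, and $|X|\le M_{\ell(X,o)}$. Since $M_{j+1}\le2M_j$ and $M_{j+2}\ge2M_j$, we obtain for integers $h,D,d\ge0$ that
\begin{align}
\ell(X,o)\le n+h-D\quad&\Longrightarrow\quad |X|\le2^{h+1-D/2}M,\label{short}\\
|X|\ge2^{-d}M\quad&\Longrightarrow\quad \ell(X,o)\ge n-2d-2.\label{long}
\end{align}

It is convenient to combine the two coordinates. For $s_p\le t<s_p+1$ put $\Phi_p(t)=x_p(t)$ and $\Phi_p(t+1)=a+y_p(t)$, and extend by $\Phi_p(t+2)=\Phi_p(t)+a+b$. Each $\Phi_p$ is nondecreasing, and $\Phi_q(t)\ge\Phi_p(t)+1$ whenever $q$ overtakes $p$ at time $t$. Summing over the turns of a path gives the following.

\begin{obs}\label{potential}
Let $t<t'$. A rising path in $X$ from $p$ to $q$ with all turns in $(t,t')$ has length at most $\Phi_q(t')-\Phi_p(t)$.
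\end{obs}

\subsection{Labelings}
An \emph{arc} of a wire is its part over an interval of time, taken modulo $1$. A \emph{labeling} selects disjoint arcs on each wire and gives them labels, so that arcs of different wires with the same label never cross. It is an \emph{$\eta$-labeling} if all but at most $\eta N$ wires are \emph{regular}, meaning that at most $\eta N$ of their crossings (modulo $1$) lie outside their labeled arcs. Throughout, $s\ge1$ bounds the number of labeled arcs on a wire, and $T$ bounds the total number of labels.

For example, let $o$ be the top wire at time $0$, and take ranks in $P\setminus\{o\}$ relative to $o$. By Lemma \ref{join} with $B=\{o\}$, the rank box has sides at most $n$. In particular $N\le4^n+1$. Label each maximal arc of constant rank by that rank, and give all of $o$ a label of its own. By \eqref{incomp} this is a labeling. It covers every crossing and has $s\le2n+1$ and $T\le(n+1)^2+1$. We call it the \emph{basic labeling}.

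A wire $p$ \emph{passes} a set $B$ if it is separated from $B$ and all points of $p$ that meet $B$ lie on one labeled arc. Divide the wires that pass $B$ into \emph{classes}, according to the label of this arc and the side of $B$ on which they start. There are at most $2T$ classes, and \emph{each class avoids $B$}.

To make most wires pass, we use the partition of Willard \cite{Willard}, which works equally well for pseudolines.

\begin{lemma}\label{bundles}
Fix a labeling, let $0<\gamma<1$, and let $|X|\ge16(3s/\gamma)^{10}$. Then $X$ has a partition into $r\le4(3s/\gamma)^5$ sets, called \emph{bundles}, of sizes between $|X|/2r$ and $2|X|/r$, with the following property. If a wire has at most $\gamma|X|$ crossings outside its labeled arcs, then it passes all but at most $3\gamma r$ bundles.
\end{lemma}

\begin{proof}
We first split $X$ into four parts of size at least $m=\lfloor|X|/4\rfloor$ such that no point meets all four. Let $D(t)$ consist of the $2m$ lowest wires of $X$ at time $t$, and put $L=D(0)$ and $R=X\setminus L$. During $[0,1]$ the number $|D(t)\cap L|$ goes from $2m$ to $0$ in unit steps. Choose a time $t^*$ without crossings at which it equals $m$, and put $D=D(t^*)$. On $[0,t^*]$ the set $L\cap D$ lies strictly below $R\setminus D$. On $[t^*,1]$ the set $R\cap D$ lies strictly below $L\setminus D$. These are the four parts.

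Iterating $j$ times gives $r=4^j$ bundles of size at least $\lfloor|X|/r\rfloor$, of which any point meets at most $3^j$. Take $j$ minimal with $(4/3)^j\ge3s/\gamma$. Then $r\le4(3s/\gamma)^5$, and the bounds on the sizes follow from $|X|\ge r^2$.

On the given wire, mark the endpoints of the labeled arcs and the point at time $0$. The marked points meet at most $(2s+1)3^j\le\gamma r$ bundles. Any other bundle is either passed, or crossed entirely outside the labeled arcs. The latter happens for at most $2\gamma r$ bundles.
\end{proof}

\begin{lemma}\label{pair}
Fix an $\eta$-labeling, and let $W$ satisfy $|W|\ge100\eta N$ and $|W|\ge16(300s)^{10}$. Then $W$ contains disjoint sets $A_0,B_0$ of size $\Omega(|W|/s^5)$ such that at least half the wires of each pass the other. Consequently, $W$ contains two sets of size $\Omega(|W|/s^5T)$ that avoid each other.
\end{lemma}

\begin{proof}
Apply Lemma \ref{bundles} to $W$ with $\gamma=1/100$. For bundles $A_0,B_0$, let $\varphi(A_0,B_0)$ be the fraction of the wires of $A_0$ that do not pass $B_0$. On average over all ordered pairs, irregular wires contribute at most $2/100$ to $\varphi$, and regular wires at most $3/100$. So some pair has $\varphi(A_0,B_0)+\varphi(B_0,A_0)\le1/10$. These bundles are distinct, since $\varphi(A_0,A_0)=1$. For the last assertion, take a largest class in each.
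\end{proof}

Say that $P$ is \emph{$(S,\Delta)$-tame} if for every $0<\eta\le1/2$ it has an $\eta$-labeling with
\[
s\le(S/\eta)^5,\qquad T\le(\Delta/\eta)^{2000}.
\]
The basic labeling shows that $P$ is $(n,n)$-tame. The following is our main lemma.

\begin{lemma}\label{improve}
For every $\alpha>0$ there are constants $C\ge2$ and $n_0$ such that the following holds whenever $n\ge n_0$ and $N\ge\alpha M$. If $P$ is $(S,\Delta)$-tame with $2\le S\le\Delta\le n^2$, then $P$ is $(C\log\Delta,\ CS\log\Delta)$-tame.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{avoid} and of the upper bound in Theorem \ref{main}]
Since $N\le4^n+1$, we may assume that $n$ is large. Let $\Delta\ge2$ be the least integer for which $P$ is $(\Delta,\Delta)$-tame, so that $\Delta\le n$. By Lemma \ref{improve}, $P$ is $(C\log\Delta,C\Delta\log\Delta)$-tame. A second application shows that $P$ is $(\Delta',\Delta')$-tame for some $\Delta'=O(\log^2\Delta)$. By minimality, $\Delta$ is bounded in terms of $\alpha$.

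Thus $P$ has a $\frac1{100}$-labeling with $s$ and $T$ bounded. Lemma \ref{pair} with $W=P$ gives sets $A,B$ of size at least $\beta N$ that avoid each other. This proves Theorem \ref{avoid}.

By Lemma \ref{join}, one of $\ell(A,o)$ and $\ell(B,o')$ is at most $n$, so one of the two sets has at most $M$ wires. Taking $\alpha=1$, we conclude that $N<M$ or $N\le M/\beta$. Hence $g^*(n)=O(2^n/\sqrt n)$.
\end{proof}

\section{Improving a labeling}\label{sec:improve}

We prove Lemma \ref{improve} with the help of three further lemmas. In these, $n$ is large, $d$ is an integer with $1\le d\le\sqrt n$, and the implied constants are absolute. A set is \emph{$d$-dense} if it has at least $2^{-d}M$ wires. Distances between lattice points are measured in the maximum norm.

\subsection{Merging classes}
If a set is covered by $2^d$ classes, passing to one of them may cost a factor $2^d$. For dense sets we can obtain avoidance at a cost polynomial in $d$.

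\begin{lemma}\label{merge}
Let $A$ and $B$ be $d$-dense. Suppose that $B$ avoids $A$, and that $A$ is a union of at most $2^d$ sets that avoid $B$. Then there are $Y\subseteq A$ and $Z\subseteq B$ that avoid each other, with $|Y|=\Omega(|A|/d^2)$ and $|Z|=\Omega(|B|/d)$.
\end{lemma}

\begin{proof}
Assume that $A$ starts below $B$, and order $B$ as in Observation \ref{order}. Let $B_1$ consist of its first $\lceil|B|/2\rceil$ wires. Let $o$ be the last wire of $B_1$, and $o^*$ the last wire of $B$. A wire $p\in A$ overtakes these at times $0<s_p<s_p^*<1$, and we call $(s_p,s_p^*)$ its \emph{window}. In its window, $p$ meets $B$ but not $B_1$. Take ranks in $A$ relative to $o$.

Suppose that $X\subseteq A$ avoids $B$, and that $z_p(s_p^*)=(x,y)$ for all $p\in X$. Take a longest rising path in $X$ in $o$-phase $0$, and let $p$ be its first wire. Its turns do not meet $B$, so they occur after $s_p^*$. We may therefore precede it by a path of length $x$ that attains $x_p(s_p^*)$. The added turns have $o$-phase $0$ and negative $o^*$-phase, so they lie in windows. Thus no turn of the combined path meets $B_1$, and Lemma \ref{join} gives
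\[
x+\ell_0(X,o)\le n-\ell_0(B_1,o')
\]
for $o'\in A$. The same argument one unit later gives $y+\ell_1(X,o)\le n-\ell_1(B_1,o')$. Adding these and using \eqref{long} for $B_1$, we get $\ell(X,o)\le n+2d+4-(x+y)$. By \eqref{short},
\[
|X|\le2^{2d+5-(x+y)/2}M .
\]
Hence, for a suitable integer $D=O(d)$, the number of wires $p\in A$ with $x_p(s_p^*)+y_p(s_p^*)>D$ is at most
\[
2^d\sum_{j>D}(j+1)\,2^{2d+5-j/2}M\ \le\ |A|/2 .
\]

Each of the other wires changes its rank at most $D$ times up to time $s_p^*$. Split $B\setminus B_1$ into $2D$ consecutive blocks of nearly equal size. For some block $Z$, at least $|A|/4$ of these wires have constant rank while they meet $Z$ during $(0,1)$. This rank has at most $(D+1)^2$ possible values. Let $Y$ consist of the wires with the most frequent value. By \eqref{incomp}, $Y$ avoids $Z$.
\end{proof}

\subsection{Rigidity}
Let $Y$ and $Z$ avoid each other, fix $w\in Z$, and take ranks in $Y$ relative to $w$. For $p\in Y$ and another wire $o$, let $z_p[o]$ be the rank of $p$ at its crossing with $o$ in $[s_p,s_p+1)$. We show that, under suitable hypotheses on $o$, this rank hardly depends on $p$.

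\begin{lemma}\label{rigid}
There is an absolute integer constant $C_1$ with the following property. Let $Y,Z,w$ be as above, let $B$ avoid $Y\cup Z$, and let $Z'\subseteq Z$ avoid $B$. Suppose that $Y$, $Z'$ and $B$ are $d$-dense. Let $o\in B$, and suppose that all crossings between $Y$ and $Z$ during $(0,1)$ lie on the same side of $o$.

Then the rank box contains a lattice point $z^*$ such that every $X\subseteq Y$ that avoids $B$ has at most $2^{-3d}M$ wires $p$ with $\|z_p[o]-z^*\|>C_1d$.
\end{lemma}

\begin{proof}
Assume that $Y$ starts below $Z$. Fix $w'\in Y$, and put $a=\ell_0(Y,w)$ and $b=\ell_1(Y,w)$. Lemma \ref{join} gives $\ell_0(Z',w')\le n-a$ and $\ell_1(Z',w')\le n-b$. Together with \eqref{long} for $Y$ and $Z'$, this yields
\begin{equation}\label{tight}
|a+b-n|=O(d),\qquad \ell_0(Z',w')\ge n-a-O(d).
\end{equation}

The crossings between $Y$ and $Z$ during $(0,1)$ have a common $o$-phase $j$. So those during $(1,2)$ have $o$-phase $j+1$, and those during $(2,3)$ have $o$-phase $j+2$. For $i=0,1$ put $c_i=n-\ell_{j+i}(B,w')$. By \eqref{long},
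\begin{equation}\label{budget}
c_0+c_1\le n+O(d).
\end{equation}

Fix a longest rising path $\zeta$ in $Z'$ in $w'$-phase $0$. Its turns lie above $Y$. On each of its wires, they occur after the crossings with $Y$ in $(1,2)$ and before those in $(2,3)$. So they have $o$-phase $j+1$ or $j+2$. Let $\zeta_1$ and $\zeta_0$ be their numbers in these two phases, respectively, and define
\[
x^*=c_0-\zeta_0,\qquad y^*=c_1+x^*-a,\qquad z^*=(x^*,y^*).
\]
By \eqref{tight} and \eqref{budget}, we have $c_1-\zeta_1\le a-x^*+O(d)$.

Now let $X\subseteq Y$ be a non-empty set that avoids $B$, and suppose that $z_p[o]=z=(x,y)$ for all $p\in X$. Note that the crossing which defines $z_p[o]$ is the one at which $p$ enters $o$-phase $j+1$. We bound $|X|$ in two ways.

First take a longest rising path $\xi$ in $X$ in $w$-phase $0$. Its turns lie above $Z$. On each of its wires, they occur after the crossings with $Z$ in $(0,1)$ and before those in $(1,2)$. Let $\xi_0$ and $\xi_1$ be the numbers of its turns in $o$-phases $j$ and $j+1$. By the definition of ranks and Observation \ref{potential}, $\xi_0\le x$ and $\xi_1\le a-x$.

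Follow $\xi$, turn onto the first wire of $\zeta$ during $(1,2)$, and follow $\zeta$. Then turn onto the first wire of $\xi$ during $(2,3)$, and follow $\xi$ shifted by two units. This is a rising path in $Y\cup Z$, and only the two connecting turns can meet $B$. Applying Lemma \ref{join} to its parts in $o$-phases $j+1$ and $j+2$ gives $\xi_1+\zeta_1\le c_1$ and $\xi_0+\zeta_0\le c_0$. Therefore
\[
\ell_0(X,w)\le\min(x,x^*)+\min(a-x,a-x^*)+O(d)=a-|x-x^*|+O(d).
\]
Since $\ell_1(X,w)\le b$, it follows that
\begin{equation}\label{first}
\ell(X,w)\le n+O(d)-|x-x^*|.
\end{equation}

Second, put $u=a+y-x$. When a wire $p\in X$ enters the $o$-phases $j+1$, $j+2$ and $j+3$, the function $\Phi_p$ has the values $x$, $a+y$ and $a+b+x$. By Observation \ref{potential} and Lemma \ref{join},
\[
\ell_{j+1}(X,o)\le\min(u,c_1),\qquad \ell_{j+2}(X,o)\le\min(a+b-u,c_0).
\]
The sum is at most $a+b-(u-c_1)$, and also at most $c_0+c_1-(c_1-u)$. Hence
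\begin{equation}\label{second}
\ell(X,o)\le n+O(d)-|u-c_1|.
\end{equation}

As $u-c_1=(y-y^*)-(x-x^*)$, one of $|x-x^*|$ and $|u-c_1|$ is at least $\|z-z^*\|/2$. From \eqref{first}, \eqref{second} and \eqref{short} we obtain
\[
|X|\le2^{O(d)-\|z-z^*\|/4}M .
\]
For a general $X$ that avoids $B$, sum this over all $z$ with $\|z-z^*\|>C_1d$. There are $8i$ lattice points at distance $i$ from $z^*$, so the sum is at most $2^{-3d}M$ when $C_1$ is large. Finally, project each coordinate of $z^*$ into the rank box. This does not increase its distance from any rank.
\end{proof}

\subsection{Popular points}
Put $\rho=C_1d$. With ranks as above, say that a staircase is \emph{near} a lattice point if it has a vertex within distance $\rho$ of it. A lattice point of the rank box is \emph{popular} if at least three quarters of the staircases of $Y$ are near it.

\begin{lemma}\label{popular}
If $Y$ and $Z$ are $d$-dense, then only $O(d^5)$ lattice points lie within distance $\rho$ of a popular point.
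\end{lemma}

\begin{proof}
The staircases have $\lambda\le n+O(d)$ steps, by Lemma \ref{join} and \eqref{long}. Call $x+y$ the \emph{level} of $(x,y)$. If a staircase is near $(x,y)$, then its vertex at level $x+y$ has first coordinate within $3\rho$ of $x$. Put $L=256(6\rho+1)^2$.

Suppose that there are $2h\ge4$ popular points whose levels are pairwise at least $L$ apart. At least half of the staircases are near $h$ or more of them. There are at most $4^h$ ways to choose $h$ of the points, and their levels divide $[0,\lambda]$ into $h+1$ intervals. We count the staircases near the chosen points one interval at a time. In an interval of length $m$, the number of horizontal steps has at most $6\rho+1$ possible values. So the interval offers at most $2^m$ continuations, and at most $(6\rho+1)2^m/\sqrt m$ if $m\ge1$.

The longest interval has length at least $\lambda/(h+1)$, and at least $h-2$ others have length at least $L$. Since the staircases are distinct,
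\[
2^{-d-1}M\ \le\ 4^h\cdot2^\lambda\,(6\rho+1)\sqrt{\frac{h+1}{\lambda}}\cdot16^{-(h-2)} .
\]
Here $2^\lambda/\sqrt\lambda=O(M_\lambda)\le2^{O(d)}M$, and therefore $h=O(d)$.

Thus a maximal family of popular points with levels pairwise at least $L$ apart has $O(d)$ members. Every popular point has its level within $L$ of that of some member. Some staircase is near both, so the two points are at distance $O(L)$. All the points to be counted therefore lie in $O(d)$ squares of side $O(d^2)$.
\end{proof}

\subsection{Proof of Lemma \ref{improve}}
Fix $0<\eps\le1/2$. We have to construct an $\eps$-labeling. If $\eps\le1/n$ the basic labeling will do, so assume that $\eps>1/n$. Put
\[
\sigma=S/\eps,\qquad \delta=\lceil\log(\Delta/\eps)\rceil=O(\log n).
\]
From now on the implied constants may depend on $\alpha$. Call a set \emph{dense} if it has at least $2^{-O(\delta)}N$ wires. Since $N\ge\alpha M$, a dense set is $d$-dense for some $d=O(\delta)$. Dense sets have size exponential in $n$, whereas all other parameters below are polynomial in $n$. So the conditions involving $s^{10}$ in Lemmas \ref{bundles} and \ref{pair} hold when $n\ge n_0$.

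\begin{claim}\label{piece}
Every $P'\subseteq P$ with $|P'|\ge\eps N$ contains a set of $\Omega(\sigma^{-1612}\delta^{-2}N)$ wires that can be labeled with $O(\delta^5)$ labels, each used at most once on a wire, so that each of these wires has at most $\eps N$ crossings with $P$ outside its labeled arcs.
\end{claim}

This implies the lemma. Remove such sets one after another, using new labels each time, until fewer than $\eps N$ wires remain. The result is an $\eps$-labeling with $s=O(\delta^5)$ and $T=O(\sigma^{1612}\delta^7)$. As $\delta\le2(\log\Delta)/\eps$, these are at most $(C\log\Delta/\eps)^5$ and $(CS\log\Delta/\eps)^{2000}$ for a suitable $C$.

\begin{proof}[Proof of Claim \ref{piece}]
Put $\eta=\eps^2/10^4$. Let $\mathcal L$ be an $\eta$-labeling given by tameness. It has $s=O(\sigma^{10})$ and $T\le2^{O(\delta)}$.

\emph{Step 1: a set that almost every wire passes.}
At least $\eps N/2$ wires of $P'$ are regular. Apply Lemma \ref{bundles} to these wires with $\gamma=2\eta/\eps$, obtaining $O(\sigma^{60})$ bundles. By averaging, one of them, say $W$, is passed by all but $(3\gamma+\eta)N\le\eps N/1000$ wires of $P$. We have $|W|=\Omega(\sigma^{-61}N)$.

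Apply Lemma \ref{bundles} also to $P$, with $\gamma=\eta$. This gives a partition $\mathcal B$ into $r=O(\sigma^{60})$ bundles. The wires of $W$ are regular. So for each of them, the bundles of $\mathcal B$ that it does not pass contain at most $6\eta N$ wires in total.

\emph{Step 2: an avoiding pair inside $W$.}
By tameness there is an $\eta'$-labeling with $\eta'=|W|/100N$, having $s'=O(\sigma^{310})$ and $T'\le2^{O(\delta)}$. We use it in this step only. Let $A_0,B_0\subseteq W$ be given by Lemma \ref{pair}. Let $A$ consist of all wires of $A_0$ that pass $B_0$, and let $B$ be a largest class among the wires of $B_0$ that pass $A_0$.

Then $|A|=\Omega(\sigma^{-1611}N)$, and $A$ is a union of at most $2T'$ sets that avoid $B$. Moreover, $B$ avoids $A$, and both sets are dense. Lemma \ref{merge} gives dense sets $Y_0\subseteq A$ and $Z_0\subseteq B$ that avoid each other, with $|Y_0|=\Omega(|A|/\delta^2)$.

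\emph{Step 3: shrinking the pair.}
Order $Y_0$ and $Z_0$ as in Observation \ref{order}, and split each into $m=\lceil200/\eps\rceil$ consecutive blocks of nearly equal size. Let $o$ be a wire separated from $W$. The crossing of $p\in Y_0$ and $q\in Z_0$ in $(0,1)$ lies on the side of $o$ where $W$ starts exactly when it precedes the crossing with $o$ along $p$, or equivalently along $q$. The pairs $(p,q)$ with this property form a down-set in the product of the two orders. Hence at most $2m$ of the $m^2$ pairs of blocks have crossings on both sides of $o$. We say that $o$ \emph{splits} these pairs.

Choose a pair of blocks $Y,Z$ that is split by at most $2N/m\le\eps N/100$ wires. Both blocks are dense, and $|Y|=\Omega(\sigma^{-1612}\delta^{-2}N)$. Fix $w\in Z$ and take ranks in $Y$ relative to $w$.

\emph{Step 4: most wires cross $Y$ near a popular point.}
We return to $\mathcal L$. Call $o\in P$ \emph{good} if the following hold.
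\begin{enumerate}
\item The wire $o$ passes $W$ and does not split the pair $Y,Z$.
\item The set $B_o$ has at least $\eta N/2rT$ wires. Here $B_o$ consists of the wires that lie in the same bundle of $\mathcal B$ as $o$ and in the same class with respect to $W$.
\item The bundle of $o$ is passed by all but an $\eps/16$ fraction of $Y$, and by all but an $\eps/16$ fraction of $Z$.
\end{enumerate}
Condition (1) excludes at most $\eps N/1000+\eps N/100$ wires, and (2) excludes at most $\eta N$ more. By Step 1 and Markov's inequality, (3) excludes at most $2\cdot96\eta N/\eps\le\eps N/50$ wires. So all but $\eps N/8$ wires are good.

Let $o$ be good. The set $B_o$ is dense and avoids $Y\cup Z$. By (3), some dense subset $Z'$ of $Z$ avoids $B_o$. Also by (3), all but $\eps|Y|/16$ wires of $Y$ are covered by $2T$ sets that avoid $B_o$.

Choose $d=O(\delta)$, independent of $o$, so that $Y$, $Z'$ and $B_o$ are $d$-dense and $2^d\ge\max(2T,16/\eps)$. Lemma \ref{rigid} provides a point $z^*(o)$ such that $\|z_p[o]-z^*(o)\|\le\rho$ for all but
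\[
\eps|Y|/16+2T\cdot2^{-3d}M\ \le\ \eps|Y|/8
\]
wires $p\in Y$. In particular, $z^*(o)$ is popular.

\emph{Step 5: the new labels.}
As labels we use the lattice points within distance $\rho$ of a popular point. By Lemma \ref{popular} there are $O(\delta^5)$ of them. On each $p\in Y$, give the label $z$ to the arc on which $p$ has rank $z$, if there is one. By \eqref{incomp} this is a labeling. By Step 4, for all but an $\eps/4$ fraction of the pairs $(p,o)\in Y\times P$, the crossing of $p$ with $o$ lies on a labeled arc of $p$. Hence at least half the wires of $Y$ have at most $\eps N$ crossings outside their labeled arcs. These wires form the required set.
\end{proof}

\section{The lower bound}\label{sec:lower}

As in \cite{BSV}, we use the extremal sets for the cups--caps theorem \cite{ES2}. A \emph{cup} is a set of points on the graph of a convex function, and a \emph{cap} is a set on the graph of a concave function. Let $Q(a,b)$ be a single point if $a=0$ or $b=0$. Otherwise let $Q(a,b)=L\cup R$, where $L$ is a copy of $Q(a-1,b)$ and $R$ is a copy of $Q(a,b-1)$ placed to its right. We choose the copies so that $R$ lies above every line spanned by $L$, and $L$ lies below every line spanned by $R$. The set $Q(a,b)$ has $\binom{a+b}{a}$ points. Its cups have at most $a+1$ points, and its caps have at most $b+1$ points.

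\begin{lemma}\label{lower}
A cyclic subset of $Q(a,b)$ has at most $a+b+5$ points.
\end{lemma}

It follows that $f^*(n)>M_{n-6}$ for $n\ge6$, which completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Lemma \ref{lower}]
Let $K$ be cyclic. The dual cell gives a partition $K=K_1\cup K_2$, with one part possibly empty, such that every point of $K$ lies on a line that weakly separates $K_1$ from $K_2$. By induction we may assume that $K$ meets both $L$ and $R$.

Let $p,q,r\in K_i\cap L$, in this order from left to right, and let $z\in K\cap R$. If the three points form a cup, then $z-q$ is a positive combination of $p-q$ and $r-q$. The separating line through $q$ then shows that $z\in K_i$. If they form a cap, both coefficients are negative, and $z\in K_{3-i}$. Thus, if $K_i$ meets $R$, then $K_i\cap L$ is a cup and $K_{3-i}\cap L$ is a cap. Symmetrically, if $K_i$ meets $L$, then $K_i\cap R$ is a cap and $K_{3-i}\cap R$ is a cup. In particular, each of $K\cap L$ and $K\cap R$ has at most $a+b+1$ points.

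If both parts meet $R$, then each $K_i\cap L$ is both a cup and a cap. So $|K\cap L|\le4$ and we are done. The same applies if both parts meet $L$. In the remaining case one of $K\cap L$ and $K\cap R$ is a cup and the other is a cap, so $|K|\le a+b+2$.
\end{proof}

\section{Further remarks}

The two kinds of cyclic sets can also be bounded separately, at the cost of a polynomial factor. Here a double chain means a set of wires that bound a common cell not containing $\infty$.

\begin{theorem}
Suppose that in a generalized configuration of $N$ points in general position, every set in convex position has at most $u$ points and every double chain has at most $v$ points. Then $N=O\big((u+v)^7\,2^{(u+v)/2}\big)$.
\end{theorem}

\begin{proof}
Put $n=\max(u,v)$. The bound is immediate if $N=O(n^{10})$. Otherwise the basic labeling and Lemma \ref{pair} give sets $A,B$ of size $\Omega(N/n^7)$ that avoid each other. The two parts of Observation \ref{cells} hold with $u$ and $v$, respectively, in place of $n$. So the proof of Lemma \ref{join} gives $\ell(A,o)+\ell(B,o')\le u+v$, and one of the two sets has at most $2^{(u+v)/2}$ wires.
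\end{proof}

\begin{remark}
If only convex polygons are forbidden, Lemma \ref{join} gives the bound $n$ in the even phases alone. The estimate \eqref{tight} needs it in both parities, and this is why the proof does not apply to $f(n)$.
\end{remark}

\end{document}
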